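\documentclass[10pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the universality of ODE blow up for semilinear wave equations\\
in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which self--similar solutions of $\psi_{tt}-\Delta\psi=\psi^p$ can
describe generic blow up in space dimensions $d\leq 5+\frac{4}{p-1}$, for all
integers $p\geq 2$ and without symmetry assumptions.
Every such solution, except for the ODE blow up and its images under symmetries,
has at least $d+2$ unstable modes.
As a consequence, for generic data every asymptotically self--similar
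point of the blow up surface has the ODE profile.
We also show that universality can fail in high dimensions: for the nonlinearity
$|\psi|\psi$ in dimension $12$, an open set of smooth radial data leads to
self--similar blow up with a different profile.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Consider the equation
\begin{equation}
\label{eq_wave}
\psi_{tt}-\Delta\psi=\psi^p
\end{equation}
for a real function $\psi$ on $\R\times\R^d$, where $p\geq 2$ is an integer.
Throughout, $a:=\frac{2}{p-1}$ and $c_0:=a(a+1)$.
The simplest singular solution is the ODE blow up
$\psi^T(t,x)=c_0^{1/(p-1)}(T-t)^{-a}$, called the \emph{fundamental
self--similar solution} in \cite{D}.
On the basis of radial simulations for $d=3$, Bizo\'n, Chmaj and Tabor \cite{BCT}
conjectured that it governs generic blow up. The same is expected in higher
dimensions, see \cite{GMS} and the introduction of \cite{O}.

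The rigorous evidence in higher dimensions is local. Donninger \cite{D} proved a first
nonlinear stability theorem for radial perturbations in $d=3$. The symmetry assumption
was removed in \cite{DS}, Ostermann \cite{O} covered all dimensions and powers, and
Kadar and Li \cite{KL} treated whole blow up surfaces.
Such theorems cannot exclude a second stable mechanism, and there are many candidates.
Infinite families of self--similar solutions were found in \cite{BMW,DD}, explicit ones
in \cite{GS,CGS}, and some are stable up to finite codimension \cite{K,GS,CGS}.
Their unstable modes have been studied case by case, and no classification of the
non--radial profiles is available.
For $d\leq 3$ the wave propagator is positive, which gives a comparison principle
\cite{CF}. This tool is lost for $d\geq 4$.

In this paper we rule out every self--similar competitor of $\psi^T$ in a range which
contains all powers in dimensions $d\leq 5$. We also construct a stable competitor in
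dimension $12$.

\subsection{Overview}

Our first result, Theorem \ref{thm_main}, assumes
\begin{equation}
\label{eq_range}
d\leq 5+\frac{4}{p-1}.
\end{equation}
This includes every energy supercritical power for $d=3,4,5$, the cubic equation up to
$d=7$ and the quadratic equation up to $d=9$.
We prove that any self--similar solution which is not a symmetry image of $\psi^T$
has at least $d+2$ unstable modes.
We deduce that the data which produce such a profile \emph{anywhere} on the
blow up surface form a meagre set of Gaussian measure zero.

The proof rests on the following observation. Modes with growth rate $e^{\lambda\tau}$
in similarity coordinates solve an elliptic equation on the unit ball which degenerates
on the boundary. There, the coefficient of the normal derivative is $2(a+\lambda)+3-d$.
If this number is nonnegative, the equation obeys a maximum principle although the
evolution does not. Translations produce modes with $\lambda=1$, and for them the sign
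condition is exactly \eqref{eq_range}.
Hence either the translation modes span a line, which singles out $\psi^T$, or there is
a real eigenvalue $\lambda>1$. In the second case we find $d+2$ unstable modes. The
$d+1$ coordinates of the blow up point are too few to compensate them.

Our second result, Theorem \ref{thm_counter}, concerns
\begin{equation}
\label{eq_waveF}
\psi_{tt}-\Delta\psi=F(\psi),\qquad F(\psi):=\psi^p\operatorname{sgn}\psi,
\qquad (d,p)\in\{(12,2),(12,3),(15,5)\}.
\end{equation}
Thus $F(\psi)$ is $|\psi|\psi$, $|\psi|^3$ or $|\psi|^5$, and $\psi^T$ is still a stable
solution by \cite{O}.
We exhibit an open set of smooth, compactly supported radial data whose solutions first
blow up at the origin, at the self--similar rate, with a profile that is not the
fundamental one.
The mechanism is that the zero set of $\psi$ touches an incoming light cone. This is a
stable event, and it creates a weak singularity of order $p+\frac32$ on the cone.
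For the pairs in \eqref{eq_waveF}, focusing amplifies this singularity precisely to the
self--similar size.

\subsection{Additional remarks}

The idea of testing a principal eigenvalue against translation modes is due to Colding
and Minicozzi \cite{CM} in mean curvature flow. It was used for the semilinear heat
equation in \cite{WWW}. For radial waves in $d=3$, the zeros of the gauge mode are
combined with Sturm's theorem in \cite{BMW}.
The similarity coordinate framework follows \cite{D,DS,O}, and the passage from the
index bound to genericity is a transversality argument of the usual kind.
That a rough nonlinearity generates singularities at the zeros of a smooth solution was
shown for heat and Schr\"odinger equations in \cite{CDW,PT}.

We do not settle the full conjecture for Eq.~\eqref{eq_wave} in $d\geq 4$.
Theorem \ref{thm_main} says nothing about blow up which is not asymptotically
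self--similar, or about dimensions outside \eqref{eq_range}.
Theorem \ref{thm_counter} disproves the higher--dimensional conjecture in the radial
class, but it uses the finite smoothness of $F$ at zero, and we make no claim about
non--radial perturbations.

\subsection{Notation}

We write $\Box:=\partial_t^2-\Delta$, $B$ for the open unit ball in $\R^d$, and
$\mc{H}^k:=H^k(B)\times H^{k-1}(B)$. The integer $k$ is always larger than $\frac d2+1$.
Elements of $\mc{H}^k$ are denoted by $\mb{u}=(u_1,u_2)$.
Initial data $\mb{f}=(\psi,\psi_t)|_{t=0}$ belong to the separable Fr\'echet space
$\mc{D}:=C^\infty(\R^d)\times C^\infty(\R^d)$.
We use the standard local theory freely: finite speed of propagation, persistence of
regularity and smooth dependence on the data.
The symbol $\lesssim$ indicates an inequality up to a constant.

\section{Derivation of the equations}

\subsection{Similarity coordinates and operator formulation}

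For $X=(T,x_0)$ with $T>0$ let $\Gamma_X:=\{0\leq t<T,\ |x-x_0|\leq T-t\}$.
To a function $\psi$ on $\Gamma_X$ we associate
$$ \Phi(\tau)(\xi):=\big(e^{-a\tau}\psi,\;e^{-(a+1)\tau}\psi_t\big)
(T-e^{-\tau},x_0+e^{-\tau}\xi),\qquad \xi\in\overline{B}. $$
In these variables the free wave equation defines a semigroup $S_0$.
With $D:=\xi\cdot\nabla$, its generator acts as
$$ \mb{u}\mapsto\big(-(D+a)u_1+u_2,\;\Delta u_1-(D+a+1)u_2\big). $$

\begin{lemma}
\label{lem_free}
$S_0$ is strongly continuous on $\mc{H}^k$ and $\|S_0(\tau)\|\lesssim e^{-a\tau}$.
\end{lemma}

\begin{proof}
See Appendix \ref{app_free}.
\end{proof}

Eq.~\eqref{eq_wave} becomes
\begin{equation}
\label{eq_duhamel}
\Phi(\tau)=S_0(\tau-\tau_0)\Phi(\tau_0)
+\int_{\tau_0}^\tau S_0(\tau-\tau')\big(0,\Phi_1(\tau')^p\big)\,d\tau'.
\end{equation}
For $\sigma\in\R$ we set $L_\sigma:=-\Delta+(D+\sigma)(D+\sigma+1)$, so that
$$ \Box\Big[(-t)^{-\sigma}\varphi\big(\tfrac{x}{-t}\big)\Big]
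=(-t)^{-\sigma-2}(L_\sigma\varphi)\big(\tfrac{x}{-t}\big). $$
If $\sigma>0$, let $R_\sigma g$ be the first component of
$\int_0^\infty e^{-(\sigma-a)\tau}S_0(\tau)(0,g)\,d\tau$.
By Lemma \ref{lem_free}, $R_\sigma:H^{k-1}(B)\to H^k(B)$ is bounded and
norm--continuous in $\sigma$, for every admissible $k$.
Since the integral is the resolvent of the generator, $L_\sigma R_\sigma g=g$.

\subsection{Profiles and self--similar points}

A \emph{profile} is a nonzero $U\in C^\infty(\overline B)$ with $L_aU=U^p$.
It defines the stationary solution $\mb{U}:=(U,(D+a)U)$ of Eq.~\eqref{eq_duhamel}.
We call $U$ \emph{fundamental} if
$$ U(\xi)=c\,(1-|\beta|^2)^{a/2}(1-\beta\cdot\xi)^{-a},\qquad
c\in\R,\quad c^{p-1}=c_0,\quad |\beta|<1. $$
These are the profiles of the Lorentz transforms of $\psi^T$ and, for odd $p$, of $-\psi^T$.

We say that $X$ is a \emph{self--similar point} of a solution $\psi$, with profile $U$,
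if $\psi$ is smooth on $\Gamma_X$, $\Phi_1$ is uniformly bounded, and
$\Phi_1(\tau)\to U\neq0$ in the sense of distributions on $B$ as $\tau\to\infty$.
No rate of convergence is required, and $T$ need not be the first blow up time.

\begin{lemma}
\label{lem_conv}
At a self--similar point, $U$ is a profile and $\Phi(\tau)\to\mb{U}$ in every $\mc{H}^k$.
\end{lemma}

\begin{proof}
Since $\Phi_1$ is bounded, the Moser estimate and interpolation give
$\|\Phi_1^p\|_{H^{k-1}}\leq\varepsilon\|\Phi\|_{\mc{H}^k}+C_\varepsilon$ for any $\varepsilon>0$.
We insert this in Eq.~\eqref{eq_duhamel} and use Lemma \ref{lem_free}. For small
$\varepsilon$ it follows that $\Phi$ is bounded in $\mc{H}^k$, for every $k$.
By the equation, the same holds for all its $\tau$--derivatives.
Compactness now shows $\Phi_1(\tau)\to U$ in $C^\infty(\overline B)$, and interpolation
in $\tau$ shows that $\partial_\tau\Phi_1$ and $\partial_\tau^2\Phi_1$ tend to zero.
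The claim follows by passing to the limit in the equation.
\end{proof}

\section{The linearized operator}

\subsection{Spectral properties}

Fix a profile $U$ and put $V:=pU^{p-1}$. Let $S$ be the semigroup obtained by linearizing
Eq.~\eqref{eq_duhamel} at $\mb{U}$.
The perturbation $\mb{u}\mapsto(0,Vu_1)$ is compact on $\mc{H}^k$, so $S(1)-S_0(1)$ is
compact. By Lemma \ref{lem_free}, the essential spectral radius of $S(1)$ is at most
$e^{-a}<1$.
The spectrum of $S(1)$ outside the closed unit disc therefore consists of finitely many
eigenvalues of finite multiplicity. We denote the corresponding spectral projection by
$P$ and its rank by $\ind U$.

Define
$$ \mc{N}_\sigma:=\{\varphi\in C^\infty(\overline B):L_\sigma\varphi=V\varphi\}. $$
If $0\neq\varphi\in\mc{N}_\sigma$, then $(\varphi,(D+\sigma)\varphi)$ is an eigenfunction
of the generator of $S$ with eigenvalue $\lambda=\sigma-a$. Thus
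\begin{equation}
\label{eq_count}
\sum_{\sigma>a}\dim\mc{N}_\sigma\leq\ind U<\infty.
\end{equation}

\subsection{A maximum principle}

The operator $L_\sigma$ is elliptic in $B$. On $\partial B$ it reduces to
\begin{equation}
\label{eq_bdry}
L_\sigma\varphi=-\Delta_{\partial B}\varphi+(2\sigma+3-d)\,\partial_r\varphi
+\sigma(\sigma+1)\varphi.
\end{equation}
At a boundary minimum we have $\Delta_{\partial B}\varphi\geq0$ and $\partial_r\varphi\leq0$.
Consequently, if $2\sigma+3\geq d$, then
\begin{equation}
\label{eq_mp}
L_\sigma\varphi\leq\sigma(\sigma+1)\varphi\quad
\mbox{at every local minimum of $\varphi$ relative to $\overline B$.}
\end{equation}
We also need the function $q(\xi):=1-|\xi|^2$.
Applying $\Box$ to the product of $t^2-|x|^2$ with a function homogeneous of degree
$-\sigma-2$ gives
\begin{equation}
\label{eq_shift}
L_\sigma(q\varphi)=q\,L_{\sigma+2}\varphi-2(2\sigma+3-d)\varphi.
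\end{equation}

\begin{proposition}
\label{prop_principal}
Let $\sigma_0>0$ and $2\sigma_0+3\geq d$. Assume that $\mc{N}_\sigma=\{0\}$ for all
$\sigma>\sigma_0$. Then $\mc{N}_{\sigma_0}$ is either trivial or spanned by a function
which is positive on $\overline B$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $\varphi\geq0$ be smooth on $\overline B$ and not identically zero,
and suppose that $(L_{\sigma_0}-V)\varphi=c$ for a constant $c\geq0$.
We claim that $\varphi>0$ on $\overline B$.
In $B$ this is the strong maximum principle.

Suppose first that $2\sigma_0+3>d$. With $M:=\max|V|$ we have $(L_{\sigma_0}+M)\varphi\geq0$.
By Eq.~\eqref{eq_shift}, $(L_{\sigma_0}+M)q<0$ on some collar $\{r_0\leq|\xi|\leq1\}$.
Choose $\varepsilon>0$ with $\varphi\geq\varepsilon q$ on $|\xi|=r_0$.
By \eqref{eq_mp}, $\varphi-\varepsilon q$ has no negative minimum on the collar, so
$\varphi\geq\varepsilon q$ there.
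At a zero of $\varphi$ on $\partial B$ we would have $\partial_r\varphi\leq-2\varepsilon$,
and Eq.~\eqref{eq_bdry} would give $c<0$.

Now suppose that $2\sigma_0+3=d$. Then $\varphi$ solves
$-\Delta_{\partial B}\varphi+(\sigma_0(\sigma_0+1)-V)\varphi=c$ on the connected manifold
$\partial B$. Hence it is either positive there or vanishes identically there.
In the second case $c=0$ and $\varphi=q\tilde\varphi$ with $\tilde\varphi$ smooth.
Eq.~\eqref{eq_shift} then gives $0\neq\tilde\varphi\in\mc{N}_{\sigma_0+2}$, contrary to the
hypothesis. This proves the claim.

\emph{Step 2.} The operator $R_\sigma V$ is compact on $H^k(B)$.
Since $R_\sigma$ gains one derivative, the kernel of $I-R_\sigma V$ consists of smooth
functions and is contained in $\mc{N}_\sigma$.
For $\sigma>\sigma_0$ we can therefore define
$\varphi_\sigma:=(I-R_\sigma V)^{-1}R_\sigma1$.
This function is smooth, depends continuously on $\sigma$ in $H^k(B)\subset C(\overline B)$,
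and solves $(L_\sigma-V)\varphi_\sigma=1$.

If $\sigma(\sigma+1)>\max V$, then \eqref{eq_mp} shows $\varphi_\sigma>0$.
For any $\sigma>\sigma_0$, \eqref{eq_mp} also shows that a nonnegative $\varphi_\sigma$
has no zero. By connectedness, $\varphi_\sigma>0$ for all $\sigma>\sigma_0$.

Put $c_\sigma:=\|\varphi_\sigma\|_{H^k}^{-1}$ and $\hat\varphi_\sigma:=c_\sigma\varphi_\sigma$.
Then $\hat\varphi_\sigma=R_\sigma V\hat\varphi_\sigma+\frac{c_\sigma}{\sigma(\sigma+1)}$.
As $\sigma\downarrow\sigma_0$, this identity shows first that $c_\sigma$ stays bounded, and
then that $\hat\varphi_\sigma$ stays bounded in $H^{k+1}(B)$.
A subsequence converges in $H^k(B)$ to a smooth $\varphi_*\geq0$ of norm one with
$(L_{\sigma_0}-V)\varphi_*=c\geq0$. By Step 1, $\varphi_*>0$ on $\overline B$.

\emph{Step 3.} Let $0\neq\chi\in\mc{N}_{\sigma_0}$. After a change of sign,
$\theta:=\max(\chi/\varphi_*)>0$.
The function $\theta\varphi_*-\chi$ is nonnegative, has a zero, and is mapped to
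$\theta c\geq0$ by $L_{\sigma_0}-V$. By Step 1 it vanishes identically.
\end{proof}

\subsection{Counting the unstable modes}

\begin{proposition}
\label{prop_index}
Assume \eqref{eq_range} and let $U$ be a profile which is not fundamental.
Then there is a $\sigma_*>a+1$ such that $\mc{N}_{\sigma_*}$ is spanned by a positive
function, and $\ind U\geq d+2$.
\end{proposition}

\begin{proof}
Let $u(t,x):=(-t)^{-a}U(\frac{x}{-t})$ on the cone $\mc{C}:=\{t<0,\ |x|\leq-t\}$.
We identify $\mc{N}_\sigma$ with the space of smooth solutions of $\Box v=pu^{p-1}v$ on
$\mc{C}$ which are homogeneous of degree $-\sigma$.
For every $e\in\R^{1+d}$ we have $\partial_eu\in\mc{N}_{a+1}$. Set
$$ W:=\{e\in\R^{1+d}:\partial_eu=0\}. $$

Every nonzero $e\in W$ is spacelike. Otherwise, through each point of $\mc{C}$ there would
be a half--line parallel to $e$ which stays in $\mc{C}$ and on which $t\to-\infty$.
Since $|u|\lesssim|t|^{-a}$, this would force $u=0$.
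In particular $\dim W\leq d$.

If $\dim W=d$, then $u$ depends only on the time coordinate of some Lorentz frame. By
homogeneity and the equation, $U$ is then fundamental.
Hence $\dim W\leq d-1$, and the translation modes span a subspace of $\mc{N}_{a+1}$ of
dimension $d+1-\dim W\geq2$.

Condition \eqref{eq_range} says that $2(a+1)+3\geq d$.
By Proposition \ref{prop_principal}, $\mc{N}_\sigma\neq\{0\}$ for some $\sigma>a+1$.
By \eqref{eq_count} there is a largest such $\sigma$, which we call $\sigma_*$.
A second application of Proposition \ref{prop_principal} shows that $\mc{N}_{\sigma_*}$ is
spanned by a positive solution $v$.

It remains to find $\dim W$ further modes. For $e\in W$ we have
$\partial_ev\in\mc{N}_{\sigma_*+1}=\{0\}$.
Let $\ell_e(t,x):=e^0t-\sum_{j=1}^de^jx^j$. Then
$\Box(\ell_ev)=\ell_e\Box v+2\partial_ev=\ell_e\Box v$. Thus
$\ell_ev\in\mc{N}_{\sigma_*-1}$, where $\sigma_*-1>a$.
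These modes are independent of the translation modes. Indeed, if
$\ell_ev=\partial_{e'}u$, then applying $\partial_e$ gives $\ell_e(e)v=0$, and $e=0$
because $W$ is spacelike. Now \eqref{eq_count} yields
$$ \ind U\geq1+(d+1-\dim W)+\dim W=d+2. \qedhere $$
\end{proof}

\begin{remark}
The bound is sharp. The explicit profile for $d=7$, $p=3$ has exactly one unstable mode
besides the eight translation modes \cite{GS}.
\end{remark}

\begin{remark}
For the defocusing nonlinearity $-\psi^p$ with $p$ odd we have $V\leq0$, and \eqref{eq_mp}
gives $\mc{N}_{a+1}=\{0\}$. So in the range \eqref{eq_range} the defocusing equation has
no profile at all, radial or not.
\end{remark}

\section{The nonlinear problem}

\subsection{Solutions trapped near a profile}

Fix $k$ and a profile $U$. There are numbers $1<\gamma_1<\gamma_2$ and an equivalent
norm on $\mc{H}^k$ such that
$$ \|\mb{u}\|_*=\max\{\|P\mb{u}\|_*,\|(I-P)\mb{u}\|_*\}, $$
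$$ \|S(1)P\mb{u}\|_*\geq\gamma_2\|P\mb{u}\|_*,\qquad
\|S(1)(I-P)\mb{u}\|_*\leq\gamma_1\|(I-P)\mb{u}\|_*. $$

\begin{lemma}
\label{lem_cone}
There is an $\eta_U>0$ with the following property. If two solutions $\Phi,\Psi$ of
Eq.~\eqref{eq_duhamel} stay within distance $\eta_U$ of $\mb{U}$ in $\mc{H}^k$ for all
$\tau\geq\tau_0$, then $\Theta:=\Phi-\Psi$ satisfies
$$ \|P\Theta(\tau_0)\|_*\leq\|(I-P)\Theta(\tau_0)\|_*. $$
\end{lemma}

\begin{proof}
Since $H^k(B)$ is an algebra, Duhamel's formula for $S$ and Gronwall's inequality give
$$ \|\Theta(\tau+1)-S(1)\Theta(\tau)\|_*\leq C\eta_U\|\Theta(\tau)\|_*. $$
Choose $\eta_U$ so that $C\eta_U<\frac12(\gamma_2-\gamma_1)$.
If $\|P\Theta(\tau)\|_*>\|(I-P)\Theta(\tau)\|_*$, then the same inequality holds at
$\tau+1$, and $\|P\Theta(\tau+1)\|_*\geq\frac12(\gamma_1+\gamma_2)\|P\Theta(\tau)\|_*$.
Iterating this contradicts the boundedness of $\Theta$.
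\end{proof}

\subsection{The set of trapped data}

For $n\in\mathbb{N}$ let $\mc{Z}_{U,n}$ be the set of pairs $(\mb{f},X)$ with $T>e^{-n}$
such that the solution with data $\mb{f}$ is smooth on $\Gamma_X$ and
$\|\Phi(\tau)-\mb{U}\|_{\mc{H}^k}\leq\eta_U$ for all $\tau\geq n$.

\begin{proposition}
\label{prop_null}
Let $\ind U\geq d+2$ and let $\mc{D}_0\subset\mc{D}$ be a dense subspace.
Every point of $\mc{Z}_{U,n}$ has a neighborhood $\mc{V}\times K$ with the following
property. The projection $E$ of $\mc{Z}_{U,n}\cap(\mc{V}\times K)$ to $\mc{D}$ is closed,
and there is a $(d+2)$--dimensional subspace of $\mc{D}_0$ whose translates all meet $E$
in sets of Hausdorff dimension at most $d+1$.
\end{proposition}

\begin{proof}
Let $(\mb{f}_0,X_0)\in\mc{Z}_{U,n}$. The map $G(\mb{f},X):=\Phi(n)\in\mc{H}^k$ is defined
near this point. It is of class $C^1$ with respect to $X$ and the $H^{k+2}\times H^{k+1}$
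norm of $\mb{f}$ on a fixed ball.

The derivative $\partial_{\mb{f}}G(\mb{f}_0,X_0)$ has dense range. To see this, extend the
potential $p\psi^{p-1}$ smoothly from the truncated cone to the slab
$0\leq t\leq T_0-e^{-n}$. Any smooth element of $\mc{H}^k$ can be extended to $\R^d$ and
used as final data for the linearized equation, which we then solve backwards.

Choose a linear map $A:\R^{d+2}\to\operatorname{rg}P$ with $\|Ay\|_*\geq|y|$.
By density there is a linear map $y\mapsto\mb{h}_y\in\mc{D}_0$ such that
$$ \|\partial_{\mb{f}}G(\mb{f},X)\mb{h}_y-Ay\|_*\leq\tfrac14|y|,\qquad
\|\partial_XG(\mb{f},X)\|\leq C $$
on a neighborhood $\mc{V}\times K$ of $(\mb{f}_0,X_0)$.
We take $\mc{V}$ closed and convex, and $K$ a compact ball.
Note that $y\mapsto\mb{h}_y$ is injective.

Suppose that $(\mb{f}+\mb{h}_y,X)$ and $(\mb{f}+\mb{h}_{y'},X')$ belong to
$\mc{Z}_{U,n}\cap(\mc{V}\times K)$. Then
$$ G(\mb{f}+\mb{h}_y,X)-G(\mb{f}+\mb{h}_{y'},X')=A(y-y')+\mb{e},\qquad
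\|\mb{e}\|_*\leq\tfrac14|y-y'|+C|X-X'|. $$
Eq.~\eqref{eq_duhamel} does not depend on the vertex, so Lemma \ref{lem_cone} applies to
the two solutions. It gives $|y-y'|\leq2\|\mb{e}\|_*$, and hence
$$ |y-y'|\leq4C|X-X'|. $$
Therefore $\{y:\mb{f}+\mb{h}_y\in E\}$ is a Lipschitz image of a subset of $K\subset\R^{d+1}$.

Finally, $\mc{Z}_{U,n}\cap(\mc{V}\times K)$ is closed by the continuity of $G$ and
continuous dependence for Eq.~\eqref{eq_duhamel}. Since $K$ is compact, $E$ is closed.
\end{proof}

\section{A second stable blow up mechanism}
\label{sec_counter}

In this section $(d,p)$ and $F$ are as in Eq.~\eqref{eq_waveF}, and all functions are
radial. We put $m:=\frac{d-1}{2}$ and $\nu:=p+\frac32$.
In each of the three cases,
\begin{equation}
\label{eq_crit}
m-\nu=a.
\end{equation}
Given $T>0$, we use null coordinates $(s,b)$ defined by $t=T+s-b$ and $r=s+b$.
The backward lightcone of $(T,0)$ is $\{s\leq0\}$, and the line $t=0$ is $\{b=T+s\}$.
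For $w=r^m\psi$, Eq.~\eqref{eq_waveF} reads
\begin{equation}
\label{eq_null}
w_{sb}=m(m-1)r^{-2}w-r^mF(r^{-m}w).
\end{equation}
Let $\mc{D}_*\subset\mc{D}$ be the space of radial data supported in $\{r\leq7\}$.

\subsection{A reference solution}

We first construct solutions of the \emph{polynomial} equation \eqref{eq_wave} whose zero
set touches a light cone from outside. We write $\psi_-:=\max\{-\psi,0\}$.

\begin{lemma}
\label{lem_ref}
There is an $A>0$ such that for every $\Lambda>0$ there is a nonempty open set
$\mc{O}\subset\mc{D}_*$ with the following property.
For data in $\mc{O}$, Eq.~\eqref{eq_wave} has a smooth solution $\psi_0$ on
$[0,\frac32]\times\R^d$ with $|\psi_0|\leq A$, and there are $T\in(\frac12,\frac32)$ and
$b_0\in(0,T)$ such that:
\begin{enumerate}
\item $\psi_0>0$ on the closure of $\Gamma_{(T,0)}$, except at the point $(s,b)=(0,b_0)$,
where
$$ \psi_0=\partial_b\psi_0=0,\qquad \partial_b^2\psi_0>0,\qquad \partial_s\psi_0<0; $$
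\item $I(s):=\int_s^{T+s}(\psi_0)_-^p\,db\leq\Lambda s^{p+1/2}$ for all $s>0$.
\end{enumerate}
Moreover, $s^{-p-1/2}I(s)$ has a positive limit as $s\to0+$.
\end{lemma}

\begin{proof}
\emph{Construction.} We first find one such solution, with $T=1$.
Fix $M\in C_c^\infty(0,2)$, $M\geq0$, which is positive on $[\frac14,1]$ except for a zero
at $\frac34$ with $M''(\frac34)>0$.
After multiplying $M$ by a large constant we have
\begin{equation}
\label{eq_kick}
\int_0^{3/4}\big(m(m-1)M-M^p\big)\,dy<0.
\end{equation}
Fix a smooth $\chi\geq0$ with $\chi=1$ on $(-\infty,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$.

Let $\eta>0$ be small and $\varepsilon:=\eta^{3/2}$. The constants below do not depend on $\eta$.
Let $h(t)$ solve $h''=h^p$ with $h(0)=\varepsilon$, $h'(0)=0$. For $|t|\leq4$ we have
$\varepsilon\leq h\leq2\varepsilon$ and $|h'|\lesssim\varepsilon$. Put
$$ \tilde w:=r^mh(t),\qquad b_1:=1-\eta,\qquad y:=\frac{b-b_1}{\eta},\qquad
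\mu(b):=\chi(y)\tilde w(0,b)+M(y). $$
On the rectangle $-\eta\leq s\leq3$, $b_1\leq b\leq4$ we solve the Goursat problem
$$ w_{sb}=m(m-1)r^{-2}w-r^{m-mp}w^p,\qquad w(s,b_1)=\tilde w(s,b_1),\qquad w(0,b)=\mu(b). $$
The function $\mu$ is bounded and supported in an interval of length $2\eta$.
As long as $|w-\mu|\leq1$, integration in $b$ therefore gives
$|w_s|\lesssim\eta+\int_{b_1}^b|w-\mu|\,db'$.
By Gronwall's inequality, for small $\eta$ there is a smooth solution on the whole
rectangle, with
\begin{equation}
\label{eq_goursat}
|w_s|\lesssim\eta,\qquad|w-\mu|\lesssim\eta|s|,\qquad|w_b-\mu'|\lesssim\mu+\eta.
\end{equation}
By uniqueness, $w=\tilde w$ near $b=b_1$.
Hence $\psi_0:=r^{-m}w$ for $b\geq b_1$ and $\psi_0:=h(t)$ for $b\leq b_1$ defines a smooth
solution of Eq.~\eqref{eq_wave} on $\{0\leq t\leq\frac32,\ t+r\leq7\}$.

We cut off its data in $6\leq r\leq7$. This changes the solution only where $t+r>6$.
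For $t\leq\frac32$ that region is determined by the data on $r\geq3$, which are $O(\eta)$
in $C^1\times C^0$ by \eqref{eq_goursat}.
By the one--dimensional theory the modified solution, again called $\psi_0$, is smooth and
$O(\eta)$ there. Thus $|\psi_0|\leq A-1$ with $A$ independent of $\eta$.

\emph{Property 1.} For $b\leq b_1$ we have $\psi_0=h>0$.
In the rest of the cone, $y\in[0,1]$ and $|s|\leq\eta$, so $|w-\mu|\lesssim\eta^2\ll\varepsilon$.
There we also have
$$ w_s=\eta\int_0^y\big(m(m-1)M-M^p\big)\,dy'+o(\eta). $$
By \eqref{eq_kick}, $w_s<0$ for $y$ in a fixed small neighborhood $J$ of $\frac34$.
For $y\in J$ this gives $w\geq\mu=M$, with strict inequality if $s<0$.
For $y\in[0,1]\setminus J$ we have $\mu\gtrsim\varepsilon$, and hence $w>0$.
This proves property 1.

\emph{Property 2.} Let $0<s\leq\frac52$. By \eqref{eq_goursat}, $w_-\lesssim\eta s$, and
$\psi_0$ can be negative only where $b>b_1$ and $\mu\lesssim\eta s$.
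For $y\in[0,1]$ we have $\mu\gtrsim\varepsilon(y-\frac34)^2$.
So the set of $b\in[s,1+s]$ with $\psi_0<0$ has measure at most
$C\eta(\eta s/\varepsilon)^{1/2}+s\lesssim s^{1/2}$.
It follows that $I(s)\lesssim\eta^ps^{p+1/2}$.
The same bound holds for $s>\frac52$, where $\psi_0=O(\eta)$ and has bounded support.
We fix $\eta$ so small that property 2 holds with $\Lambda/2$.

\emph{Openness.} Nearby data give solutions which are close in $C^3$.
Near $(0,b_0)$ their zero set is a graph $s=\varsigma(b)$ with a nondegenerate minimum.
We redefine $T$ so that the minimum value is $0$. Then property 1 persists.
Near the point of contact, $\psi_0=-\alpha s+\beta(b-b_0)^2+\dots$ with $\alpha,\beta>0$.
The substitution $b-b_0=s^{1/2}b'$ gives
$$ s^{-p-1/2}I(s)\to\int_\R(\alpha-\beta b'^2)_+^p\,db'>0\qquad(s\to0+), $$
uniformly for nearby data. For $s$ bounded away from zero, $I(s)$ depends continuously on
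the data. Hence property 2 persists as well.
\end{proof}

\subsection{The contraction mapping}

Fix data in $\mc{O}$. Since $\psi_0\geq0$ in the cone, it solves Eq.~\eqref{eq_waveF} there.
Outside the cone we write $\psi=\psi_0+r^{-m}z$ on
$$ \Omega:=\{0\leq s\leq b\leq T+s,\ b>0\}, $$
which is the part of the slab $0\leq t\leq T$ where $s\geq0$, with the vertex removed.
By Eq.~\eqref{eq_null}, $z_{sb}=N(z)+g$ with
$$ N(z):=m(m-1)r^{-2}z-r^m\big[F(\psi_0+r^{-m}z)-F(\psi_0)\big],\qquad
g:=2(-1)^pr^m(\psi_0)_-^p. $$
We require $z=0$ on $s=0$ and zero data at $t=0$. This leads to
\begin{equation}
\label{eq_z}
z(s,b)=-\iint_{\{(s',b')\in\Omega:\ s'\leq s,\ b'\geq b\}}\big[N(z)+g\big]\,db'\,ds'.
\end{equation}

\begin{proposition}
\label{prop_z}
If $\Lambda$ is small enough in terms of $A$, then Eq.~\eqref{eq_z} has a continuous
solution with $|z|\lesssim\Lambda s^\nu$.
There is a continuous function $Z\not\equiv0$ on $\{0\leq s\leq b,\ b>0\}$, homogeneous of
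degree $\nu$, such that $z-Z=o(s^\nu)$ uniformly as $b\to0$.
\end{proposition}

\begin{proof}
\emph{Existence.} We consider continuous $z$ which vanish for $r-t\geq7$. This property is
preserved by the right--hand side of Eq.~\eqref{eq_z}, so only $r\leq10$ matters.
If $|z|,|\tilde z|\leq s^\nu$, then $|r^{-m}z|,|r^{-m}\tilde z|\leq r^{-a}$ by \eqref{eq_crit}.
Since $a(p-1)=2$, it follows that
$$ |N(z)-N(\tilde z)|\leq C_1b^{-2}|z-\tilde z| $$
with $C_1$ depending only on $A$.
Put $\omega(s,b):=s^\nu e^{2C_1s/b}$ and $\|z\|:=\sup|z|/\omega$. We have
\begin{equation}
\label{eq_weight}
\int_0^s\!\!\int_b^\infty C_1b'^{-2}\omega(s',b')\,db'ds'
\leq s^\nu\int_0^s\frac{C_1}{b}e^{2C_1s'/b}\,ds'\leq\tfrac12\omega(s,b).
\end{equation}
By property 2 of Lemma \ref{lem_ref}, the contribution of $g$ to Eq.~\eqref{eq_z} is
$O(\Lambda s^\nu)$.
On the ball $\|z\|\leq e^{-2C_1}$ we have $|z|\leq s^\nu$. For small $\Lambda$, the
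right--hand side of Eq.~\eqref{eq_z} is therefore a contraction of this ball, and its fixed
point satisfies $\|z\|\lesssim\Lambda$.

\emph{The limit problem.} For small $s$, the support of $g$ lies near $b=b_0$.
By the last statement of Lemma \ref{lem_ref}, as $b\to0$ the contribution of $g$ to
Eq.~\eqref{eq_z} equals $c_1s^\nu(1+o(1))$, where $0<|c_1|\lesssim\Lambda$.
Let $N_0$ be defined like $N$ with $\psi_0=0$. The same contraction argument gives a unique
solution in the ball $\|Z\|\leq e^{-2C_1}$ of
$$ Z(s,b)=c_1s^\nu-\int_0^s\!\!\int_b^\infty N_0(Z)\,db'ds'. $$
By \eqref{eq_crit}, both this equation and the ball are invariant under
$Z\mapsto\lambda^{-\nu}Z(\lambda\,\cdot)$. Hence $Z$ is homogeneous.
The equation shows $Z=c_1s^\nu(1+O(s/b))$, so $Z\not\equiv0$.

\emph{Convergence.} Let $e(\lambda):=\sup_{b\leq\lambda}|z-Z|/\omega$, and fix a small $\lambda$.
We subtract the two integral equations at points with $b\to0$.
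The region $b'\geq\lambda$ contributes $O(s^{\nu+1}/\lambda)=o(s^\nu)$.
Next, $|F''(\zeta)|\lesssim|\zeta|^{p-2}$ implies
$$ |N(z)-N_0(z)|\lesssim|\psi_0|\,|z|\,(|\psi_0|+r^{-a})^{p-2}\lesssim s^\nu r^{a-2}, $$
whose integral is also $o(s^\nu)$.
The remaining term $N_0(z)-N_0(Z)$ is estimated by \eqref{eq_weight}.
We obtain $e(0+)\leq\frac12e(\lambda)$. Letting $\lambda\to0$ gives $e(0+)=0$.
\end{proof}

\section{The main theorems}

\begin{theorem}
\label{thm_main}
Let $p\geq2$ be an integer and $1\leq d\leq5+\frac{4}{p-1}$.
\begin{enumerate}
\item If a profile $U$ of Eq.~\eqref{eq_wave} is not fundamental, then the linearization at
$U$ has a real eigenvalue $\lambda>1$ with a positive eigenfunction, and $\ind U\geq d+2$.
\item Let $\mc{E}\subset\mc{D}$ be the set of data whose solution has a self--similar point
with a profile that is not fundamental. Then $\mc{E}$ is meagre, and it is a null set for
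every Gaussian measure on $\mc{D}$ with full support.
\item The statement of part 2 also holds within the space of radial data, for
self--similar points on the axis $x=0$.
\end{enumerate}
In particular, the fundamental profiles are the only ones that can be attained by an open
set of data.
\end{theorem}

\begin{proof}
Part 1 is Proposition \ref{prop_index}.

For part 2, cover the non--fundamental profiles by the open balls of radius $\eta_U$ around
$\mb{U}$. Since $\mc{H}^k$ is separable, countably many of these balls suffice. Let $U_j$ be
their centers.
By Lemma \ref{lem_conv}, $\mc{E}$ is contained in the projection of
$\bigcup_{j,n}\mc{Z}_{U_j,n}$ to $\mc{D}$.
As $\mc{D}\times\R^{d+1}$ is separable and metrizable, $\mc{E}$ is covered by countably many
of the closed sets $E$ from Proposition \ref{prop_null}.
Each $E$ meets all translates of some $(d+2)$--dimensional subspace in Lebesgue null sets.
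So $E$ has empty interior, and $\mc{E}$ is meagre.

Let $\mathbb{P}$ be a Gaussian measure with full support. Its Cameron--Martin space is dense
\cite{Bog}, and we take it as $\mc{D}_0$.
By Fubini's theorem $\mathbb{P}(E-\mb{h}_y)=0$ for some $y$.
Cameron--Martin translations preserve null sets, so $\mathbb{P}(E)=0$.

For part 3, note that the profile is radial. The positive function spanning
$\mc{N}_{\sigma_*}$ is then radial too. Together with the gauge mode $\partial_tu\neq0$ it
gives two radial unstable modes, while $X=(T,0)$ has only one free coordinate.
The proofs of Proposition \ref{prop_null} and part 2 apply with $d+2$ and $d+1$ replaced by
$2$ and $1$.
\end{proof}

\begin{theorem}
\label{thm_counter}
Let $(d,p)$ and $F$ be as in Eq.~\eqref{eq_waveF}.
There is a nonempty open set $\mc{O}\subset\mc{D}_*$ such that, for all data in $\mc{O}$,
Eq.~\eqref{eq_waveF} has a solution $\psi\in C^2([0,T)\times\R^d)$ for some $T>0$ with the
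following properties.
\begin{enumerate}
\item $|\psi(t,x)|\lesssim(T-t+|x|)^{-a}$.
\item As $t\to T-$,
$$ (T-t)^a\,\psi(t,(T-t)\xi)\to U(\xi)\quad\mbox{uniformly for }\xi\in\R^d, $$
where $U$ is continuous, vanishes for $|\xi|\leq1$, and satisfies
$0<\|U\|_{L^\infty}<c_0^{1/(p-1)}$.
\end{enumerate}
Thus $\psi$ first blows up at time $T$, only at the origin, at the self--similar rate and
not with a fundamental profile.
\end{theorem}

\begin{proof}
Take $\mc{O}$ from Lemma \ref{lem_ref} with $\Lambda$ small. Define $\psi:=\psi_0$ for
$s\leq0$ and $\psi:=\psi_0+r^{-m}z$ for $s\geq0$, with $z$ from Proposition \ref{prop_z}.
For $t<T$, near the axis $\psi$ equals the smooth positive function $\psi_0$.
Away from the axis, $r^m\psi$ is a continuous solution of the d'Alembert integral equation for
Eq.~\eqref{eq_null}, with smooth data and a $C^1$ nonlinearity. Hence $\psi\in C^2$.

Where $s\geq0$ we have $s\leq r$ and $r\geq T-t$. By \eqref{eq_crit},
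$|r^{-m}z|\lesssim\Lambda r^{-a}$ there. Since $\psi_0$ is bounded and has bounded support,
this gives part 1.

Set $U(\xi):=0$ for $|\xi|\leq1$ and
$$ U(\xi):=|\xi|^{-m}Z\Big(\frac{|\xi|-1}{2},\frac{|\xi|+1}{2}\Big),\qquad|\xi|\geq1. $$
The convergence in part 2 is locally uniform by Proposition \ref{prop_z} and the homogeneity
of $Z$. It is uniform because both sides are $O((T-t)^a+|\xi|^{-a})$.
Finally, $U\not\equiv0$ and $\|U\|_{L^\infty}\lesssim\Lambda$, so
$\|U\|_{L^\infty}<c_0^{1/(p-1)}$ for small $\Lambda$.
Every fundamental profile has supremum at least $c_0^{1/(p-1)}$ in absolute value on $B$,
so none of them arises as a blow up limit of $\psi$ at time $T$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_free}}
\label{app_free}

Extend $\mb{u}\in\mc{H}^k$ boundedly to $H^k(\R^d)\times H^{k-1}(\R^d)$, and let $\phi$ be the
free wave with these data at $t=-1$. By finite speed of propagation,
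$$ S_0(\tau)\mb{u}=\big(e^{-a\tau}\phi,\;e^{-(a+1)\tau}\phi_t\big)(-e^{-\tau},e^{-\tau}\,\cdot\,), $$
independently of the extension. The energy estimate gives
$\|\phi(t)\|_{H^k}+\|\phi_t(t)\|_{H^{k-1}}\lesssim\|\mb{u}\|_{\mc{H}^k}$ for $-1\leq t\leq0$.
Since $k-1>\frac d2$, the functions $\phi$ and $\phi_t$ obey the same bound in $L^\infty$.
We apply the inequality $\|v\|_{H^j(B)}\lesssim\|v\|_{L^\infty(B)}+\|\nabla^jv\|_{L^2(B)}$
with $j=k$ and $j=k-1$, and rescale. This yields
$$ \|S_0(\tau)\mb{u}\|_{\mc{H}^k}\lesssim
\big(e^{-a\tau}+e^{-(a+k-d/2)\tau}\big)\|\mb{u}\|_{\mc{H}^k}. $$
Strong continuity follows from that of the free flow and of dilations. \qed

\end{document}
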